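\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\sqrt{-1}\partial\bar\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\dm}{\,d\mu}

\begin{document}

\title[Geometric estimates with Euclidean exponents]{Geometric estimates with Euclidean exponents for compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every K\"ahler metric on a compact manifold of dimension $n\ge2$ satisfies a Sobolev inequality and local volume non-collapsing with the Euclidean exponents, up to a weight whose distribution is controlled by the logarithm of the volume density. Under a $q$-Nash entropy bound this gives the optimal Lorentz--Sobolev inequality for every $q>0$, the Weyl-order bound $\lambda_k\ge ck^{1/n}$ for $q\ge n$, and finite $2n$-dimensional Hausdorff measure of Gromov--Hausdorff limits for $q>n$.
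\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Guo, Phong, Song and Sturm \cite{GPS,GPSS1,GPSS2,GPSS3} discovered that, in K\"ahler geometry, an integral bound on the volume form can often replace a lower bound on the Ricci curvature; see also \cite{GGZ,GT,V}.

Let $(X,\omega_X)$ be a compact connected K\"ahler manifold of dimension $n\ge2$ with $\int_X\omega_X^n=1$. For a K\"ahler metric $\omega$ on $X$ and $q>0$, put
\[
V_\omega=\int_X\omega^n,\qquad I_\omega=\int_X\omega\wedge\omega_X^{n-1},\qquad \mu=\frac{\omega^n}{V_\omega}=e^F\omega_X^n,
\]
and let $\mathcal N_q(\omega)=\int_X\log^q(1+e^F)\dm$ be the $q$-Nash entropy. We write $\mathcal V(A,q,K)$ for the set of $\omega$ with $I_\omega\le A$ and $\mathcal N_q(\omega)\le K$. Norms $\|\cdot\|_p$ and means $\bar u$ refer to $\mu$. Gradients, balls $B(x,R)$ and the Laplace eigenvalues $0=\lambda_0<\lambda_1\le\cdots$ refer to $\omega$.

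For $q>n$ and $\omega\in\mathcal V(A,q,K)$, W. Zhang and Y. Zhang \cite[Theorem 1.1]{ZZ2} proved
\begin{equation}\label{old}
\|u-\bar u\|_{\frac{2nq}{nq-q+n}}\le C\|\nabla u\|_2,\qquad \mu(B(x,R))\ge cR^{\frac{2nq}{q-n}}\quad(0<R\le1),
\end{equation}
and deduced $\lambda_k\ge ck^{\frac1n-\frac1q}$. Under the stronger assumption that $e^F$ is bounded in $L^a(\omega_X^n)$ for some $a>1$, they had obtained in \cite{ZZ1}
\begin{equation}\label{oldLa}
\lambda_k\ge \frac{c_\epsilon k^{1/n}}{\log^{2+\epsilon}(k+3)},\qquad \mu(B(x,R))\ge\frac{c_\epsilon R^{2n}}{(1-\log R)^{2n+\epsilon}},
\end{equation}
and raised the question of reaching the Euclidean orders $k^{1/n}$ and $R^{2n}$.

The two exponents in \eqref{old} are optimal, by an example of Guo and Song \cite[Example 3.1]{GS}. But \eqref{old} describes only the worst points of $X$. It does not say how many such points there are, and it gives nothing when $q\le n$. We address both issues.

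\subsection{Main results}
Set $n'=\frac n{n-1}$. We denote by $\hat u$ any median of $u$, so that $\{u>\hat u\}$ and $\{u<\hat u\}$ have measure at most $\frac12$. If $u^*$ is the decreasing rearrangement of $|u|$, the Lorentz quasi-norms are
\[
\|u\|_{p,r}=\Big(\int_0^1\big(s^{1/p}u^*(s)\big)^r\,\frac{ds}s\Big)^{1/r}.
\]
For $r<p$ one has $\|u\|_p\le C(p,r)\|u\|_{p,r}$, and $L^{p,r}$ is strictly smaller than $L^p$ \cite[Section 1.4]{Gra}.

The main theorem makes no assumption on the class or on the volume form of $\omega$.

\begin{thm}\label{main}
There are $C,c>0$, depending only on $(X,\omega_X)$, such that every K\"ahler metric $\omega$ on $X$ admits a Borel function $W:X\to[1,\infty]$ with
\begin{equation}\label{tail}
\mu\{W>2t\}\le C\big(\mu\{F>t\}+e^{-t}\big),\qquad\forall t>0,
\end{equation}
and with the following properties.
\begin{itemize}
\item[(1)] (Sobolev-type inequality) For all $u\in W^{1,2}(X)$,
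\[
\big\|W^{-1/2}(u-\hat u)\big\|_{\frac{2n}{n-1},2}^2\le CI_\omega\|\nabla u\|_2^2 .
\]
\item[(2)] (Local volume non-collapsing) For all $x\in X$ and $R>0$,
\[
\mu(B(x,R))\ge\min\Big\{\frac12,\ \frac{cR^{2n}}{(I_\omega W(x))^n}\Big\}.
\]
\end{itemize}
\end{thm}

Integrating \eqref{tail} gives, for every $q>0$,
\begin{equation}\label{moment}
\int_XW^q\dm\le C(X,\omega_X,q)\,\big(1+\mathcal N_q(\omega)\big).
\end{equation}
This leads to the following estimates under a Nash entropy bound.

\begin{thm}\label{nash}
Let $A,K,q>0$ and $p=\frac{2nq}{nq-q+n}$. There are $C,c>0$, depending only on $X,\omega_X,A,q,K$, such that every $\omega\in\mathcal V(A,q,K)$ satisfies the following.
\begin{itemize}
\item[(a)] (Lorentz--Sobolev inequality) For all $u\in W^{1,2}(X)$,
\[
\|u-\hat u\|_{p,\frac{2q}{q+1}}\le C\|\nabla u\|_2 .
\]
If $q\ge1$, then $\hat u$ may be replaced by $\bar u$.
\item[(b)] (Heat trace and eigenvalues) If $q\ge n$, then for all $t>0$ and $k\ge1$,
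\[
\sum_{j\ge1}e^{-\lambda_jt}\le Ct^{-n},\qquad \lambda_k\ge ck^{1/n}.
\]
\item[(c)] (Volumes and covering numbers) If $q>n$, then every ball $B=B(x,R)$ with $R\le1$ satisfies
\begin{equation}\label{localvol}
\mu(B)^{1-\frac nq}\Big(\int_BW^q\dm\Big)^{\frac nq}\ge cR^{2n},
\end{equation}
and $X$ is covered by at most $CR^{-2n}$ balls of radius $R$. Hence every Gromov--Hausdorff limit of such metrics has $2n$-dimensional Hausdorff measure at most $C$.
\end{itemize}
\end{thm}

Since $\frac{2q}{q+1}<p$, part (a) strictly strengthens the first inequality of \eqref{old}, and it removes the hypothesis $q>n$. The second Lorentz index is below $2$, the value that truncation of \eqref{old} would give. The second inequality of \eqref{old} follows from \eqref{localvol} and \eqref{moment}; on its own it bounds the dimension of limit spaces only by $\frac{2nq}{q-n}$.

Part (b) has the order of Weyl's law. It answers the eigenvalue question of \cite{ZZ1} under a weaker hypothesis, and includes the endpoint $q=n$. It may be viewed as a K\"ahler analogue of Solomyak's $L\log L$ estimate in real dimension two \cite{So}. In a fixed K\"ahler class on a projective manifold, it matches the order of Yuan's upper bound \cite{Yu}.

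Theorem \ref{main} applies equally to other conditions on the density.

\begin{cor}\label{cor}
Suppose that $I_\omega\le A$.
\begin{itemize}
\item[(a)] If $\int_Xe^{aF}\omega_X^n\le K$ with $a>1$, then for all $x\in X$ and $R\in(0,1]$,
\[
\mu(B(x,R))\ge c(X,\omega_X,A,a,K)\,\frac{R^{2n}}{(1-\log R)^n}.
\]
\item[(b)] If $\int_XF_+^n\log^b(2+F_+)\dm\le K$ with $b>2n-1$, then
\[
\operatorname{diam}(X,\omega)\le C(X,\omega_X,A,b,K).
\]
\end{itemize}
\end{cor}

Part (a) improves \eqref{oldLa}. Part (b) was known for $b>2n$ \cite{GGZ,Liu}, and for $b=2n$ with additional iterated logarithms \cite{ZlZ}.

Remark \ref{opt} shows that both indices in Theorem \ref{nash} (a), the range $q\ge n$ in Theorem \ref{nash} (b), and both logarithmic exponents in Corollary \ref{cor} are optimal. In particular, a uniform estimate $\mu(B(x,R))\ge cR^{2n}$ fails even for bounded densities, so a weight is necessary in Theorem \ref{main}.

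\subsection{About the proof}
In Section \ref{sect-sob} we show, on any closed Riemannian manifold, that a family of barrier functions with a common error term, small in $L^1$, yields the weighted estimates. The error is removed by an obstacle problem, which is the partial balayage of potential theory (see \cite{GuS}). The last step there uses Maz'ya's truncation method \cite{M}.

In Section \ref{sect-bar} we construct the barriers. Producing subsolutions of the Laplacian from auxiliary Monge--Amp\`ere equations is the method of \cite{GPS,GPSS1}, and normalized characteristic functions are used as right hand sides in \cite{ZZ2}. For a set of measure $m$, a solution in the class $[\omega]$ may oscillate by $\log(1/m)$. The new point is to avoid this loss by solving in larger classes, at the price of the error term. The only results from K\"ahler geometry that we use are Yau's theorem and Tian's exponential estimate.

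Section \ref{sect-app} derives Theorem \ref{nash} and Corollary \ref{cor}. The passage to eigenvalues follows Li and Yau \cite{LY}.

\section{Barriers imply weighted Sobolev-type and volume estimates}\label{sect-sob}

In this section $X$ is any closed connected Riemannian manifold, $\mu$ is its normalized volume measure, and $n>1$ is a real number. Constants depend only on $n$. We write $\E(u,v)=\int\langle\nabla u,\nabla v\rangle\dm$ and $\E(u)=\E(u,u)$.

Let $T>0$ and $0\le g\in L^\infty(X)$. We say that $X$ \emph{admits $(T,g)$-barriers} if, for every compact $E\subset X$ and every $m\in(\mu(E),1)$, there is $w\in C^\infty(X)$ with
\begin{equation}\label{barrier}
0\le w\le T,\qquad \Delta w\ge m^{-1/n}(\chi_E-g)-1 .
\end{equation}
It is essential that $g$ is independent of $E$ and $m$.

\begin{thm}\label{general}
Let $\Lambda>0$, and suppose that $X$ admits $(2^i\Lambda,g_i)$-barriers for every integer $i\ge0$. Then there is a Borel function $W:X\to\{1,2,4,\dots\}\cup\{\infty\}$ such that
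\[
\mu\{W>2^i\}\le C\int_Xg_i\dm,\qquad\forall i\ge0,
\]
and such that (1) and (2) of Theorem \ref{main} hold with $\Lambda$ in place of $I_\omega$.
\end{thm}

\subsection{Proof of Theorem \ref{general}}
In Steps 1 and 2 we fix $i$ and write $(T,g)=(2^i\Lambda,g_i)$.

\subsection*{Step 1: An obstacle problem and the good set}
Let $\epsilon=\frac12(1-2^{-1/n})$. If $\int g\dm\ge\epsilon$, set $Y=\emptyset$. Otherwise consider
\[
J(\phi)=\frac12\E(\phi)+\int_X(\epsilon-g)\phi\dm,\qquad 0\le\phi\in W^{1,2}(X).
\]
We have $J(\phi)\ge\frac12\E(\phi)-\|g\|_2\|\phi-\bar\phi\|_2+(\epsilon-\bar g)\bar\phi$. By the Poincar\'e inequality of the fixed manifold $X$, the convex functional $J$ is coercive, so it has a minimizer $\phi$. It satisfies
\begin{equation}\label{VI}
\E(\phi,\psi)+\int_X(\epsilon-g)\psi\dm\ge0\qquad\text{whenever }\psi\in W^{1,2}(X),\ \phi+\psi\ge0 .
\end{equation}
Taking $\psi=-\min\{\phi,\delta\}$ gives $\int(\epsilon-g)\min\{\phi/\delta,1\}\dm\le0$. As $\delta\to0$ we get $\epsilon\,\mu\{\phi>0\}\le\int g\dm$.

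Fix a Borel representative of $\phi$. Let $Y$ be the set of points of $\{\phi=0\}$ all of whose neighborhoods meet $\{\phi=0\}$ in positive measure. It differs from $\{\phi=0\}$ by a null set. In both cases,
\begin{equation}\label{good}
\mu(X\setminus Y)\le\epsilon^{-1}\int_Xg\dm .
\end{equation}

\subsection*{Step 2: Weak integrability of Green potentials of subsets of $Y$}
Let $\Omega$ be a Borel set with $\mu(\Omega)\le\frac12$. The functions in $W^{1,2}(X)$ that vanish a.e.\ outside $\Omega$ form a Hilbert space $H(\Omega)$ with inner product $\E$. For a Borel set $E\subset Y\cap\Omega$ of positive measure, define its \emph{potential} $v\in H(\Omega)$ by
\begin{equation}\label{pot}
\E(v,\psi)=\frac1{\mu(E)}\int_E\psi\dm,\qquad\forall\psi\in H(\Omega).
\end{equation}
Testing with the negative part of $v$ shows $v\ge0$. We claim that
\begin{equation}\label{weak}
\mu\{v>s\}\le C(T/s)^{n'},\qquad\forall s>0 .
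\end{equation}

Put $v_s=(v-s)_+$, $y(s)=\int v_s\dm$ and $m(s)=\mu\{v>s\}\le\frac12$. For smooth $\psi\ge0$, test \eqref{pot} with $\psi\min\{v_s/\delta,1\}$. Drop the nonnegative term in which the derivative falls on the second factor, and let $\delta\to0$. This gives
\begin{equation}\label{kato}
\E(v_s,\psi)\le\frac1{\mu(E)}\int_E\psi\dm ,
\end{equation}
which extends by density to all $0\le\psi\in W^{1,2}(X)$. Since $\phi=0$ on $E$, we get $\E(v_s,\phi)\le0$. Then \eqref{VI} with $\psi=v_s$ yields
\begin{equation}\label{small}
\int_Xgv_s\dm\le\epsilon\,y(s).
\end{equation}

Suppose $m(s)>0$. Let $w$ be a barrier for a compact set $E_0\subset\{v>s\}$ and a number $m\in(m(s),1)$. By \eqref{kato} with $\psi=T-w$, and by \eqref{small},
\[
T\ge\int_Xv_s\Delta w\dm\ge m^{-1/n}\Big(\int_{E_0}v_s\dm-\epsilon\,y(s)\Big)-y(s).
\]
Let $E_0$ exhaust $\{v>s\}$ in measure and let $m\downarrow m(s)$. Since $1\le(1-2\epsilon)m(s)^{-1/n}$, we obtain
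\[
\epsilon\,y(s)\le T\,m(s)^{1/n}.
\]
The function $y$ is Lipschitz and $y'=-m(s)$ a.e. Hence $(y^{1-n})'\ge(n-1)(\epsilon/T)^n$ as long as $y>0$, and so $y(s)\le CT^{n'}s^{-1/(n-1)}$. Now \eqref{weak} follows from $s\,m(2s)\le y(s)$.

As a consequence, every Borel set $E'$ of positive measure satisfies
\begin{equation}\label{avg}
\frac1{\mu(E')}\int_{E'}v\dm\le\frac1{\mu(E')}\int_0^\infty\min\{\mu(E'),C(T/s)^{n'}\}\,ds\le CT\mu(E')^{-1/n'} .
\end{equation}

\subsection*{Step 3: The weight and the volume estimate}
Let $Y_i$ be the set from Step 1 for the index $i$, and define
\[
W(x)=\inf\{2^i:x\in Y_i\}.
\]
The bound on $\mu\{W>2^i\}$ follows from \eqref{good}.

Suppose that $W(x)=2^i$ and $m=\mu(B(x,R))\le\frac12$; otherwise (2) is trivial. Put $T=2^i\Lambda$ and $\Omega=B(x,R)$. The set $E=Y_i\cap B(x,R/2)$ has positive measure; let $v$ be its potential. Testing \eqref{pot} with $\min\{v,s\}$ gives $\int_{\{v\le s\}}|\nabla v|^2\dm\le s$.

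Now test with $(R-d(x,\cdot))_+$ and set $s_0=Tm^{-1/n'}$. By the Cauchy--Schwarz inequality, \eqref{weak} and $n'>1$,
\[
\frac R2\le\int_\Omega|\nabla v|\dm\le(s_0m)^{1/2}+\sum_{k\ge0}\Big(2^{k+1}s_0\,\mu\{v>2^ks_0\}\Big)^{1/2}\le C(s_0m)^{1/2}.
\]
Thus $R^2\le C\Lambda W(x)m^{1/n}$, which is (2).

\subsection*{Step 4: The Sobolev-type inequality}
Let $\mu(\Omega)\le\frac12$, and let $\psi\in H(\Omega)$ satisfy $\psi\ge1$ on a Borel set $E\subset\Omega$. Put $E_i=E\cap\{W=2^i\}\subset Y_i$ and $a_i=2^{-i}\mu(E_i)^{1/n'}$. We first show that
\begin{equation}\label{cap}
\sum_{i\ge0}a_i\le C\Lambda\,\E(\psi).
\end{equation}
It suffices to sum over a finite set of indices with $a_i>0$. Let $v_i\in H(\Omega)$ be the potential of $E_i$. For $i\le k$, \eqref{pot} and \eqref{avg} give
\[
\E(v_i,v_k)=\frac1{\mu(E_k)}\int_{E_k}v_i\dm\le C\Lambda\,\frac{2^{i-k}}{a_k}.
\]
So $v=\sum a_iv_i$ satisfies $\E(v)\le C\Lambda\sum_{i\le k}2^{i-k}a_i\le C\Lambda\sum a_i$. On the other hand, $\sum a_i\le\E(v,\psi)\le\E(v)^{1/2}\E(\psi)^{1/2}$. This proves \eqref{cap}.

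Let $f$ be either of the functions $(u-\hat u)_\pm$, and let $\Omega=\{f>0\}$. For $k\in\mathbb Z$, the function $\psi_k=\min\{(2^{1-k}f-1)_+,1\}$ lies in $H(\Omega)$ and equals $1$ on $\{f\ge2^k\}$. Moreover
\[
\sum_k4^k\E(\psi_k)\le4\E(f),\qquad \frac{f^2}W\le\sum_{k\in\mathbb Z}\sum_{i\ge0}4^{k+1}2^{-i}\chi_{\{f\ge2^k,\,W=2^i\}} .
\]
The functional $\|\cdot\|_{n',1}$ is a norm, and $\|\chi_E\|_{n',1}=n'\mu(E)^{1/n'}$. Hence \eqref{cap} gives $\|f^2/W\|_{n',1}\le C\Lambda\E(f)$. Adding the estimates for the two signs,
\begin{equation}\label{sobsq}
\|W^{-1/2}(u-\hat u)\|_{2n',2}^2=\|(u-\hat u)^2/W\|_{n',1}\le C\Lambda\,\E(u).
\end{equation}
This proves Theorem \ref{general}. \qed

\section{Barriers on compact K\"ahler manifolds}\label{sect-bar}

We return to the K\"ahler setting. In this section constants depend only on $(X,\omega_X)$. We take $\Delta=\operatorname{tr}_\omega\dd$ and normalize the Riemannian metric of $\omega$ so that $\Delta$ is its Laplace--Beltrami operator. Other conventions change only the constants.

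\begin{thm}\label{thm-bar}
For every K\"ahler metric $\omega$ and every $t\ge1$ there is $0\le g\in L^\infty(X)$ such that $(X,\omega)$ admits $(CI_\omega t,g)$-barriers and
\[
\int_Xg\dm\le2\mu\{F>t\}+Ce^{-t}.
\]
\end{thm}

We use two classical facts. By Yau's theorem \cite{Y}, a smooth positive volume form with the same total mass as a K\"ahler class is the volume form of a K\"ahler metric in that class. By Tian's estimate \cite{T}, there are $\alpha,C_0>0$ such that
\begin{equation}\label{alpha}
\int_Xe^{-\alpha\xi}\omega_X^n\le C_0\quad\text{for all smooth $\xi$ with }2\omega_X+\dd\xi\ge0,\ \sup_X\xi=0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm-bar}}

\subsection*{Step 1: A logarithmic $L^\infty$ estimate}
The first lemma is a quantitative form of Ko\l odziej's estimate \cite{K}, uniform in the class. We include a short proof by auxiliary equations, in the spirit of \cite{GPT}.

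\begin{lem}\label{log}
Let $\theta\le2\omega_X$ be a smooth closed real $(1,1)$-form and let $L\ge1$. Suppose that $\beta,\beta'\in[\theta]$ are K\"ahler forms with $\beta^n,\beta'^n\le e^L(\int_X\theta^n)\,\omega_X^n$. Then $\beta-\beta'=\dd w$ for a smooth $w$ with $0\le w\le CL$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the set of smooth $\phi$ with $\theta_\phi:=\theta+\dd\phi>0$ and $\sup\phi=0$. Write $\beta=\theta_\psi$ with $\psi\in\mathcal H$, and set
\[
M=\sup_{\phi\in\mathcal H}\sup_X(\phi-\psi)\in[0,-\inf\psi].
\]
By the symmetry between $\beta$ and $\beta'$, it suffices to prove $M\le CL$.

Let $\nu=\beta^n/\int\theta^n$. By \eqref{alpha} there are numbers $r_k=C(L+k)$ such that $\nu\{\xi\le-r_k\}<2^{-nk}$ for all $\xi\in\mathcal H$ and $k\ge1$. Fix $\phi\in\mathcal H$, put $u=\phi-\psi$, and define
\[
s_3=r_3,\qquad s_{k+1}=s_k+2^{1-k}(M+r_{k+1}).
\]
We claim that $\nu\{u\ge s_k\}<2^{-nk}$ for $k\ge3$. This holds for $k=3$ because $u\le-\psi$.

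Assume the claim for $k$, and let $\delta=2^{-k}$. Choose a smooth $h>0$ with $\int h\,d\nu=1$ and $h>\delta^{-n}$ on the compact set $\{u\ge s_k\}$. Solve $\theta_\xi^n=h\,\theta_\psi^n$ with $\xi\in\mathcal H$. At a maximum point of $(1-\delta)\phi+\delta\xi-\psi$ we have $\theta_\psi\ge\delta\theta_\xi$. So $h\le\delta^{-n}$, and therefore $u<s_k$, at that point. It follows that
\[
(1-\delta)u+\delta(\xi-\psi)<(1-\delta)s_k+\delta M\quad\text{on }X.
\]
Since $\psi\le0$, this gives $u<s_k+2\delta(M-\xi)$. Thus $\{u\ge s_{k+1}\}\subset\{\xi\le-r_{k+1}\}$, which proves the claim.

By continuity, $u\le\lim s_k\le M/2+CL$ on $X$. Taking the supremum over $\phi$ gives $M\le 2CL$.
\end{proof}

\subsection*{Step 2: Subsolutions in large classes}
In a large multiple of $[\omega_X]$, a large density can be produced with small oscillation.

\begin{lem}\label{large}
Let $N,L\ge1$, and let $f\ge0$ be continuous with $\int_Xf\omega_X^n\le1$ and $f\le e^LN^n$. Then there is $\psi\in C^\infty(X)$ such that
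\[
0\le\psi\le CL,\qquad \eta:=C(N+L)\omega_X+\dd\psi\ge0,\qquad\eta^n\ge f\omega_X^n .
\]
\end{lem}

\begin{proof}
Let $\omega_0$ be the Euclidean form on $\mathbb C^n$, scaled so that $\mathbb T=\mathbb C^n/\mathbb Z^{2n}$ has $\int_{\mathbb T}\omega_0^n=1$. Fix finitely many charts, each identified with the ball $B_3\subset\mathbb C^n$, such that the balls $B_1$ cover $X$ and $D^{-1}\omega_0\le\omega_X\le D\omega_0$ on each chart. Fix a cutoff $0\le\zeta\le1$ supported in $B_2$ and equal to $1$ on $B_1$.

In one chart, define
\[
h(z)=N^{-n}\max_{k\in\mathbb Z^{2n}}(\zeta f)\Big(\frac{z+k}{\sqrt N}\Big).
\]
This is a continuous function on $\mathbb T$ with $h\le e^L$ and $\int_{\mathbb T}h\omega_0^n\le\int\zeta f\omega_0^n\le C$. Choose a smooth $\tilde h$ with $h+1\le\tilde h\le h+2$, and put $b^n=\int_{\mathbb T}\tilde h\omega_0^n\in[1,C]$. By Yau's theorem and Lemma \ref{log} on $(\mathbb T,\omega_0)$, there is a periodic K\"ahler potential $\phi$ with
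\[
(\omega_0+\dd\phi)^n=b^{-n}\tilde h\,\omega_0^n,\qquad0\le\phi\le CL .
\]
Let $\phi_N(z)=Db\,\phi(\sqrt Nz)$. The form $\eta_0=DbN\omega_0+\dd\phi_N$ is positive, and
\[
\eta_0^n=D^nN^n\tilde h(\sqrt Nz)\,\omega_0^n\ge f\omega_X^n\quad\text{on }B_1 .
\]

Fix a smooth convex function $\Theta$ with $\Theta(s)=0$ for $s\le-1$ and $\Theta(s)=s$ for $s\ge1$. With $S=1+\sup\phi_N$, set
\[
\psi_0=\Theta\big(\phi_N+(S+1)\zeta-S\big).
\]
This function vanishes outside $B_2$, so it extends smoothly to $X$. It equals $\phi_N+1$ on $B_1$, and $0\le\psi_0\le CL$. Since $0\le\Theta'\le1$ and $\Theta''\ge0$, we have $\dd\psi_0\ge-C(N+L)\omega_X$ on $X$.

Let $\psi$ be the sum of the functions $\psi_0$ over all charts. For $C$ large, $\eta\ge\eta_0$ on each $B_1$, and the lemma follows.
\end{proof}

\subsection*{Step 3: The error term}
Harmonic projection for $\omega_X$ is bounded from $L^1$ to $C^0$, and the $L^1$ norm of the positive form $\omega$ is at most $CI_\omega$. So the harmonic representative $\theta$ of $[\omega]$ satisfies $\theta\le C_1I_\omega\omega_X$. Theorem \ref{thm-bar} is invariant under scaling of $\omega$, so we may assume $I_\omega=1/C_1$. Then $\theta\le\omega_X$.

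Write $V=V_\omega$. Replacing one factor $\omega$ at a time by $\theta$ gives $V\le\int_X\omega_X\wedge\omega^{n-1}\le1$. Put
\[
\tau(\beta)=\frac{\beta\wedge\omega^{n-1}}{\omega^n},\qquad\kappa=\int_X\tau(\omega_X)\dm\in[1,V^{-1}].
\]
Then $\Delta w=n\tau(\dd w)$. By the arithmetic-geometric mean inequality, $\tau(\beta)\ge(\beta^n/\omega^n)^{1/n}$ for $\beta\ge0$.

Choose a smooth $0\le\zeta_0\le1$ that equals $1$ on $\{F\le t\}$ and is supported in $\{F<t+\frac12\}$. Then $f_0=\zeta_0e^F+1-\int\zeta_0\dm$ satisfies $0<f_0\le e^{t+1}$ and $\int f_0\omega_X^n=1$. Let $\gamma\in[\omega]$ be the K\"ahler form with $\gamma^n=Vf_0\omega_X^n$. We have $\tau(\gamma)\ge1$ on $\{F\le t\}$ and $\int\tau(\gamma)\dm=1$. Hence
\begin{equation}\label{gam}
\int_X(\tau(\gamma)-1)_+\dm=\int_X(1-\tau(\gamma))_+\dm\le\mu\{F>t\}.
\end{equation}

For an integer $1\le j\le\kappa^{1/n}$, consider the K\"ahler class $[\omega]+j^n\kappa^{-1}[\omega_X]$. It has a representative bounded above by $2\omega_X$, and its volume $V_j$ is at least $j^nV$. Let $\sigma_j$ be the K\"ahler form in this class with $\sigma_j^n=V_j\omega_X^n$. Then $\int\tau(\sigma_j)\dm=1+j^n$.

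With a constant $C_2$ to be fixed in Case 3 below, define
\[
g=\chi_{\{F>t\}}+(\tau(\gamma)-1)_++\sum_{2nt<j\le\kappa^{1/n}}e^{\frac{1-j}n}\tau(\sigma_j)+C_2e^{-t}\,\frac{\tau(\omega_X)}\kappa .
\]
Since $\sum_{j>2nt}(1+j^n)e^{(1-j)/n}\le Ce^{-t}$, the required bound on $\int g\dm$ follows from \eqref{gam}.

\subsection*{Step 4: Construction of the barriers}
Let $E$ be compact and $\mu(E)<m<1$. Let $j\ge1$ be the integer with $e^{-j}\le m<e^{1-j}$. Put $E'=E\cap\{F\le t\}$, so that $\chi_{E'}\ge\chi_E-\chi_{\{F>t\}}$.

Choose a smooth $0\le\zeta\le1$ that equals $1$ on $E'$, is supported in $\{F<t+\frac12\}$, and has $\int\zeta\dm<m$. The function $f=m^{-1}\zeta e^F+1-m^{-1}\int\zeta\dm$ satisfies
\[
\int_Xf\omega_X^n=1,\qquad0<f\le\frac{e^{t+1}}m\le e^{t+1+j},\qquad f\ge\frac{e^F}m\ \text{ on }E'.
\]
In each of three cases we find $w$ satisfying \eqref{barrier} with $T=Ct$.

\subsubsection*{Case 1} $j\le2nt$. Let $\beta\in[\omega]$ be the K\"ahler form with $\beta^n=Vf\omega_X^n$. By Lemma \ref{log}, $\beta-\gamma=n\dd w$ with $0\le w\le Ct$. Then
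\[
\Delta w=\tau(\beta)-\tau(\gamma)\ge m^{-1/n}\chi_{E'}-(\tau(\gamma)-1)_+-1 .
\]
This implies \eqref{barrier} because $m<1$.

\subsubsection*{Case 2} $2nt<j\le\kappa^{1/n}$. Let $\beta\in[\sigma_j]$ be the K\"ahler form with $\beta^n=V_jf\omega_X^n$. Then $\tau(\beta)\ge jm^{-1/n}$ on $E'$. By Lemma \ref{log}, $\beta-\sigma_j=nj\dd w$ with $0\le w\le C(t+1+j)/j\le C$. We have
\[
\Delta w=j^{-1}\big(\tau(\beta)-\tau(\sigma_j)\big)\ge m^{-1/n}\chi_{E'}-\tau(\sigma_j).
\]
This implies \eqref{barrier} because $m^{-1/n}e^{(1-j)/n}\ge1$.

\subsubsection*{Case 3} $j>2nt$ and $j>\kappa^{1/n}$. Set
\[
N=1+\frac{e^{-t}m^{-1/n}}\kappa,\qquad L=(n+1)t+1+n\log\kappa .
\]
Then $f\le e^LN^n$. Take $\psi$ and $\eta$ from Lemma \ref{large}, and put $w=\psi/(n\kappa^{1/n})$. We have $0\le w\le CL\kappa^{-1/n}\le Ct$. On $E'$ we have $\tau(\eta)\ge(mV)^{-1/n}\ge(\kappa/m)^{1/n}$. Hence
\[
\Delta w\ge m^{-1/n}\chi_{E'}-C(N+L)\tau(\omega_X).
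\]
The assumptions of this case give
\[
(1+L)\kappa\le Cj^{n+1}\le Ce^{\frac j{2n}}\le Ce^{-t}m^{-1/n}.
\]
So $C(N+L)\le C_2e^{-t}m^{-1/n}/\kappa$ for a suitable $C_2=C_2(X,\omega_X)$, and \eqref{barrier} follows.

This proves Theorem \ref{thm-bar}. \qed

\subsection{Proof of Theorem \ref{main}}
Apply Theorem \ref{thm-bar} with $t=2^i$ for each $i\ge0$, and then Theorem \ref{general} with $\Lambda=CI_\omega$. We obtain (1), (2) and
\[
\mu\{W>2^i\}\le C\big(\mu\{F>2^i\}+e^{-2^i}\big).
\]
For $t\ge1$, choosing $i$ with $t\le2^i\le2t$ gives \eqref{tail}. For $t<1$, \eqref{tail} holds once $C\ge e$. \qed

\section{Geometric estimates under integral bounds on the density}\label{sect-app}

\subsection{Proof of Theorem \ref{nash}}

\subsection*{Step 1: The Lorentz--Sobolev inequality}
Let $r=\frac{2q}{q+1}$ and $f=(u-\hat u)^2/W$. Then
\[
\big((u-\hat u)^*(2s)\big)^2\le f^*(s)W^*(s),\qquad\frac2p=\frac1{n'}+\frac1q,\qquad\frac2r=1+\frac1q .
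\]
H\"older's inequality for the measure $ds/s$ gives $\|u-\hat u\|_{p,r}^2\le C\|f\|_{n',1}\|W\|_q$. Now (a) follows from \eqref{sobsq} and \eqref{moment}. If $q\ge1$, then $p>1$, so $|\bar u-\hat u|\le C\|u-\hat u\|_{p,r}$ and we may replace $\hat u$ by $\bar u$.

\subsection*{Step 2: Heat trace and eigenvalues}
Let $U=W+\|W\|_n$. By H\"older's inequality, $|\bar u-\hat u|\le\|W^{-1/2}(u-\hat u)\|_{2n'}\|W\|_n^{1/2}$. So Theorem \ref{main} (1) implies
\begin{equation}\label{mean}
\|U^{-1/2}(u-\bar u)\|_{2n'}^2\le CI_\omega\E(u).
\end{equation}
Let $P_t(x,y)$ be the heat kernel with respect to $\mu$, and put $Q_x=P_t(x,\cdot)-1$. This function has mean zero. Set
\[
h(t)=\int_X\|Q_x\|_2^2\dm(x)=\sum_{j\ge1}e^{-2\lambda_jt},\qquad\text{so that}\qquad h'(t)=-2\int_X\E(Q_x)\dm(x).
\]
H\"older's inequality gives
\[
\|Q_x\|_2^2\le\|U^{-1/2}Q_x\|_{2n'}^{\frac{2n}{n+1}}\,\|U^{n/2}Q_x\|_1^{\frac2{n+1}} .
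\]
Also $\|U^{n/2}Q_x\|_1\le(e^{t\Delta}U^{n/2})(x)+\|U^{n/2}\|_1$. As a function of $x$, the right side has $L^2$ norm at most $2\|U\|_n^{n/2}$. We integrate in $x$ and use H\"older's inequality and \eqref{mean}:
\[
h\le(-CI_\omega h')^{\frac n{n+1}}\big(4\|U\|_n^n\big)^{\frac1{n+1}} .
\]
Thus $(h^{-1/n})'\ge(CI_\omega\|W\|_n)^{-1}$, and so $h(t)\le(CI_\omega\|W\|_n/t)^n$. Since $h(1/\lambda_k)\ge e^{-2}k$, \eqref{moment} gives
\[
\lambda_k\ge\frac{c(X,\omega_X)}{I_\omega}\Big(\frac k{1+\mathcal N_n(\omega)}\Big)^{1/n}
\]
for every K\"ahler metric $\omega$. Part (b) follows, because $\mathcal N_n\le\mathcal N_q^{n/q}$ for $q\ge n$.

\subsection*{Step 3: Volumes and covering numbers}
For any K\"ahler metric $\omega$ and any ball $B=B(x,R)$ with $m=\mu(B)<\frac12$, we claim that
\begin{equation}\label{radius}
R\le C(X,\omega_X)\,I_\omega^{1/2}\int_0^ms^{\frac1{2n}}\,\big((W\chi_B)^*(s)\big)^{\frac12}\,\frac{ds}s .
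\end{equation}
The function $r\mapsto\mu(B(x,r))$ is continuous. Choose radii $R=r_0>r_1>\cdots\to0$ with $\mu(B(x,r_k))=2^{-k}m$. The ball $B(x,r_{k+1})$ contains a point $y$ with $W(y)\le(W\chi_B)^*(2^{-k-2}m)$, and $B(y,r_k-r_{k+1})\subset B(x,r_k)$. By Theorem \ref{main} (2),
\[
(r_k-r_{k+1})^2\le CI_\omega(2^{-k}m)^{1/n}(W\chi_B)^*(2^{-k-2}m).
\]
Taking square roots and summing over $k$ proves \eqref{radius}.

Now let $q>n$. Inserting $(W\chi_B)^*(s)\le(s^{-1}\int_BW^q\dm)^{1/q}$ in \eqref{radius} gives \eqref{localvol} when $m<\frac12$. When $m\ge\frac12$, \eqref{localvol} is trivial, since $W\ge1$ and $R\le1$.

As $W\ge1$, \eqref{localvol} implies $\int_BW^q\dm\ge cR^{2n}$. By \eqref{moment}, a maximal family of disjoint balls of radius $R/2$ has at most $CR^{-2n}$ members. The concentric balls of radius $R$ cover $X$. This covering bound passes to Gromov--Hausdorff limits and bounds their $2n$-dimensional Hausdorff measure. \qed

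\subsection{Proof of Corollary \ref{cor}}
In (a) we have $\mu\{F>t\}\le Ke^{-(a-1)t}$. So $W^*(s)\le C\log(e/s)$ by \eqref{tail}. If $m=\mu(B(x,R))<\frac12$, then \eqref{radius} gives $R^{2n}\le Cm\log^n(e/m)$. Inverting this inequality proves (a).

For (b), let $D$ be the diameter. Of two balls of radius $D/3$ whose centers are at distance $D$, one has measure less than $\frac12$. By \eqref{radius}, Fubini's theorem and \eqref{tail},
\[
D\le CI_\omega^{1/2}\int_0^\infty\mu\{W>t\}^{\frac1{2n}}\frac{dt}{\sqrt t}\le CI_\omega^{1/2}\Big(1+\int_1^\infty\mu\{F>t\}^{\frac1{2n}}\frac{dt}{\sqrt t}\Big).
\]
By H\"older's inequality, the last integral is at most
\[
\Big(\int_1^\infty\mu\{F>t\}\,t^{n-1}\log^b(2+t)\,dt\Big)^{\frac1{2n}}\Big(\int_1^\infty\frac{dt}{t\log^{b/(2n-1)}(2+t)}\Big)^{1-\frac1{2n}}.
\]
The first factor is at most $K^{1/(2n)}$, and the second is finite for $b>2n-1$. \qed

\begin{rem}[Optimality]\label{opt}
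We use radial metrics, as in \cite{GS,GGZ}. Let $(X,\omega_X)$ be a flat torus with $\omega_X=c_0\dd|z|^2$, in which the ball $\{|z|\le1\}$ is embedded and has volume less than $\frac12$. Put $s=\log|z|^2$. Let $y(s)$ be smooth on $(-\infty,0]$ with $y,y'>0$. Assume that $y=e^s$ near $0$ and that $y$ is a constant multiple of $e^s$ near $-\infty$. If $\Phi'=y$, then $c_0\dd\Phi(s)$ extends by $\omega_X$ to a K\"ahler metric $\omega\in[\omega_X]$. In the ball $e^F=y^{n-1}y'e^{-ns}$, and up to fixed positive factors
\[
\mu\{y<a\}=a^n,\qquad d(0,z)=\int_{-\infty}^s\sqrt{y'}\,ds,\qquad\E(u(y))=\int\Big(\frac{du}{dy}\Big)^2y'\,y^{n-1}\,dy .
\]

For the first two examples, fix a smooth $0\le\xi\le1$ supported in $(1,4)$ and equal to $1$ on $[2,3]$. Given finitely many numbers $T_k\ge1$ with $k\ge2$, solve
\[
y'=\frac y{\ell(y)},\qquad y(0)=1,\qquad\text{where }\ \ell(y)=1+\sum_k(T_k-1)\xi(4^ky).
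\]
Then $F=-\log\ell+n\int_y^1(\ell(a)-1)\frac{da}a$. So $F\le C\sum_{i\le k}(T_i-1)$ on the shell $\{4^{-k}\le y\le4^{1-k}\}$, whose measure is comparable to $4^{-nk}$.

\begin{itemize}
\item[(1)] \emph{The indices in Theorem \ref{nash}.} Let $T_k=J^{-1/q}4^{nk/q}$ for $J<k\le2J$. Then $\mathcal N_q(\omega)\le C+C\sum4^{-nk}T_k^q\le C$, uniformly in $J$. Let $u_k(y)$ equal $1$ for $4^ky\le2$, equal $0$ for $4^ky\ge3$, and be linear in between. Then $\E(u_k)\le C4^{-(n-1)k}/T_k$. Hence
\[
u=J^{-\frac{q+1}{2q}}\sum_{J<k\le2J}4^{nk/p}u_k
\]
has median $0$ and $\E(u)\le C$. On the other hand $\|u\|_{p,r}\ge cJ^{\frac1r-\frac{q+1}{2q}}$, which is unbounded for $r<\frac{2q}{q+1}$. Likewise $\|u\|_{\tilde p,r}\to\infty$ for every $\tilde p>p$ and every $r$. So neither index in (a) can be improved.

If $q<n$, then $p<2$, so $\|u-\bar u\|_2\to\infty$ and $\lambda_1\to0$. Thus (b) fails for every $q<n$. The orders $k^{1/n}$ in (b) and $R^{-2n}$ in (c) are attained by any fixed smooth metric.

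\item[(2)] \emph{The exponent in Corollary \ref{cor} (b).} Let $T_k=4^k(k\log k)^{-2}$ for $10\le k\le J$. Then
\[
\int_XF_+^n\log^{2n-1}(2+F_+)\dm\le C\sum_{k\ge10}\frac1{k\log^{2n}k}\le C .
\]
The diameter is at least $c\sum(4^{-k}T_k)^{1/2}=c\sum_{k=10}^J(k\log k)^{-1}$, which is unbounded. So the statement fails for $b=2n-1$.

\item[(3)] \emph{The exponent in Corollary \ref{cor} (a).} For large $T$, choose a smooth $h:(-\infty,0]\to(0,2]$ such that $h=1$ near $0$ and on $(-\infty,-2T-1]$,
\[
h(s)=T^{-1}e^{-n(s+2T)}\ \text{ on }[-2T,-T],\qquad\int_{-\infty}^0nhe^{ns}\,ds=1 .
\]
The last condition can be met by raising $h$ slightly on $[-2,-1]$, since the deficit is $O(e^{-nT})$. Define $y$ by $y(s)^n=\int_{-\infty}^snh(\sigma)e^{n\sigma}d\sigma$. Then $e^F=h\le2$ in the ball.

On $[-2T,-T]$, $y$ is comparable to $e^{-2T}$ and $y'$ is comparable to $e^{-2T}/T$. So this shell has width $R$ comparable to $\sqrt Te^{-T}$. Every point $x$ of $\{s\le-2T\}$ therefore satisfies
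\[
\mu(B(x,R))\le Ce^{-2nT}\le\frac{CR^{2n}}{(1-\log R)^n}.
\]
Thus the power $n$ is optimal even for bounded densities. Moreover, any weight satisfying Theorem \ref{main} (2) is at least $cT$ on a set of measure $ce^{-2nT}$. So an exponential term is needed in \eqref{tail}.
\end{itemize}
\end{rem}

\end{document}
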